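\documentclass{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dr}{\,d\rho}

\begin{document}

\title{Fault-Tolerant Facility Location:\\ a 3/2-approximation by iterative rounding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We show that metric Fault-Tolerant Facility Location with arbitrary requirements has a randomized $3/2$-approximation algorithm, measured against the standard LP-relaxation. The best earlier ratio was the $1.7245$ of Byrka, Srinivasan and Swamy. The hardness bound is $1.463$; their conjecture that this bound is tight remains open.

The algorithm opens facilities one at a time, and each opening deletes at most one unit of fractional mass. Its main new ingredient is a step for sets that hold slightly less than one unit. Such a set gets a few attempts to open a facility, and loses a small fraction of its mass after each failure.
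\end{abstract}

\section{Introduction}

An instance of Fault-Tolerant Facility Location (FTFL) consists of facilities $\F$ with opening costs $f_i\ge0$, clients $\C$ with positive integer requirements $r_j$, and a metric $c$ on $\F\cup\C$. A solution opens a set $S\subseteq\F$ and connects every client $j$ to $r_j$ distinct members of $S$. Its cost is the sum of the opening costs and the connection distances. Uncapacitated Facility Location (UFL) is the case in which all requirements are one.

After the logarithmic approximation of Jain \& Vazirani~\cite{JV}, the ratio for FTFL was brought to $2.408$ by Guha et al.~\cite{GMM}, to $2.076$ by Swamy \& Shmoys~\cite{SS}, and to $1.7245$ by Byrka, Srinivasan \& Swamy~\cite{BSS}. We know of no later improvement. Smaller ratios were obtained in special cases: $1.52$ when all requirements are equal~\cite{SS}, and $1.575$ when a site may host any number of facilities~\cite{YC}.

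Guha \& Khuller~\cite{GK} showed that already UFL is hard to approximate below $1.463\ldots$, and it was conjectured in~\cite{BSS} that this is the threshold of both problems. For UFL the conjecture is now a theorem. The ratios $1.5$~\cite{BA} and $1.488$~\cite{Li} were superseded by a result of OpenAI~\cite{OAI}, which builds on the iterative rounding of Byrka et al.~\cite{BGH} and was sharpened by Hajiaghayi, Mahdian \& Mirrokni~\cite{HMM}. In that rounding a single opening may delete arbitrarily much fractional mass, which a client in need of several facilities cannot afford.

We give a $3/2$-approximation algorithm for FTFL (Theorem~\ref{thm:main}). The guarantee holds for each facility and each client separately. Given a fractional solution $(x,y)$, facility $i$ opens with probability at most $\frac32y_i$, and client $j$ pays at most $\frac32\sum_ic_{ij}x_{ij}$ in expectation. We do not reach the conjectured value $1.463$.

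Two obstacles have to be overcome. First, the UFL algorithms split a facility into copies to obtain clusters of mass exactly one, whereas in FTFL two copies must not both open. Our \emph{draw} step handles a cluster whose last facility overshoots. It opens no facility twice, and it loses nothing in the distance estimate of Byrka \& Aardal~\cite{BA}. Second, a client may have almost one unit of mass very close to it, and this mass may be scattered among many larger clusters. It is then rounded almost independently. This is the configuration at which the analysis with a fixed scaling factor stops at $1.575$, the ratio of~\cite{BGS,YC}. Our \emph{trial} step gives such mass a chance to open a facility before it is scattered.

We borrow several ideas. The initial scaling, the notion of a special facility and the comparison with independent rounding come from~\cite{BSS}, which builds on dependent rounding~\cite{Sri}. Greedy clustering with preserved marginals is due to Chudak \& Shmoys~\cite{CS}, and the order by radius plus average distance is that of~\cite{BA}. Checking the bound one distance threshold at a time follows Li~\cite{Li}. Opening a facility, deleting mass near it, and following a potential for each client is the scheme of~\cite{BGH,OAI,HMM}. Our proofs are self-contained.

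\section{Two rounding steps}\label{sec:steps}

We maintain a vector $z\in[0,1)^{\F}$ of \emph{masses}, and write $z(K)=\sum_{i\in K}z_i$. A step acts on a set $K$ of facilities of positive mass. Fix $\eps=0.015$ and $\lambda=1-\eps$.

\paragraph{Trial.} Here $m=z(K)<1$. With probability
\[
q=\frac{\eps m}{1-m+\eps m}
\]
the trial \emph{succeeds}: it opens one facility $h\in K$, chosen with probability $z_h/m$, and sets all masses in $K$ to zero. Otherwise it \emph{fails}, and multiplies all masses in $K$ by $\lambda$.

\paragraph{Draw.} Here $K$ is ordered, its last element is $\ell$, and $z(K\setminus\{\ell\})<1\le z(K)$. Put $\delta=z(K)-1$ and $\pi=(z_\ell-\delta)/(1-\delta)$. Since $z_\ell<1$, the set $K\setminus\{\ell\}$ has mass more than $\delta$. Let $\hat z\le z$ consist of its \emph{last} $\delta$ units, so that $\hat z_h>0$ implies $\hat z_{h'}=z_{h'}$ for all later $h'\ne\ell$. Open one facility according to the distribution
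\[
\sigma_\ell=\pi,\qquad \sigma_h=z_h-\pi\hat z_h\quad(h\ne\ell).
\]
If $\ell$ opens, its mass becomes $0$ and every other $h\in K$ keeps the mass $\hat z_h$. If another facility opens, $\ell$ keeps the mass $\delta$ and all other masses in $K$ become $0$.

\medskip
The identities $q/m+(1-q)\lambda=1$ and $\pi+(1-\pi)\delta=z_\ell$ show that $\sigma$ sums to one and that both steps have the following properties, where $z'$ is the new vector.
\begin{description}
\item[(S1): marginals.] $\Pr[i\text{ opens}]+\E[z'_i]=z_i$ for every $i$.
\item[(S2): bounded deletion.] No mass increases, the total mass drops by at most one, and an opened facility is left with mass zero.
\end{description}

For the analysis, given weights $t\in[0,1]^{\F}$, we \emph{mark} each opened facility $i$ independently with probability $t_i$. Let $\Poi(u)$ be a Poisson variable with mean $u$. Write $a_+=\max\{a,0\}$ and
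\[
\Pi_r(u)=\E[(r-\Poi(u))_+]=e^{-u}\sum_{n<r}(r-n)\frac{u^n}{n!}.
\]
The function $\Pi_r$ is convex, and $\Pi_r'(u)=-\Pr[\Poi(u)<r]\in[-1,0]$.

\begin{theorem}\label{thm:poisson}
\textup{(a)} Each step satisfies
$\E[\one(\text{no marked facility opens})\,e^{-t\cdot z'}]\le e^{-t\cdot z}$.

\textup{(b)} Starting from $z$, perform a bounded number of adaptively chosen steps. Then open every facility independently with probability equal to its remaining mass. The number $X$ of marked facilities satisfies $\E[(r-X)_+]\le\Pi_r(t\cdot z)$ for every integer $r\ge1$.
\end{theorem}

The proof is in Appendix~\ref{app:poisson}. For a trial of mass $m$ and for $0\le a\le m$ we will also use the decreasing function
\begin{equation}\label{eq:Gamma}
\Gamma(a)=\frac mq\bigl(1-(1-q)e^{\eps a}\bigr)=m-(1-m)\frac{e^{\eps a}-1}{\eps}.
\end{equation}
Since $e^{\eps m}-1\le\eps m+\eps^2m^2$, we have
\begin{equation}\label{eq:Gammam}
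\Gamma(m)\ge m^2\bigl(1-\eps(1-m)\bigr)\ge0.99\,m^2\qquad\text{for }m\ge0.745 .
\end{equation}

\section{Algorithm}

\subsection{LP-relaxation}

We start from a feasible solution $(x,y)$ of
\[
\min\Bigl\{\sum_if_iy_i+\sum_{i,j}c_{ij}x_{ij}\ :\ \sum_ix_{ij}\ge r_j,\quad 0\le x_{ij}\le y_i\le1\Bigr\}.
\]
For each client $j$, fix an order of $\F$ by nondecreasing distance from $j$. We may assume that $j$ uses exactly the first $r_j$ units of $y$ in this order, as this does not increase its fractional cost. Let $B(j,\rho)=\{i\in\F:c_{ij}\le\rho\}$.

\subsection{Scaling}\label{sec:scaling}

Let $\gamma=3/2$. A facility with $\gamma y_i\ge1$ is \emph{large}. It is opened at once and gets the initial mass $z^0_i=0$. Every other facility gets $z^0_i=\gamma y_i$.

\subsection{Groups and their scores}

The \emph{age} of a facility is the number of failed trials in which it has taken part. The age of a set is the largest age of a member, or $0$ if the set is empty. We use the thresholds
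\[
(\mu_0,\dots,\mu_{10})=(.745,\,.765,\,.785,\,.805,\,.825,\,.845,\,.87,\,.895,\,.925,\,.96,\,1).
\]
List the facilities of positive mass in the order of a client $o$. The following prefixes $K$ of this list are the \emph{groups} owned by $o$.
\begin{itemize}
\item The shortest prefix with $z(K)\ge1$, if there is one. Its step is a draw.
\item Every prefix with $\mu_k\le z(K)<1$, where $k$ is its age. Its step is a trial.
\end{itemize}
The \emph{reference distribution} $\bar\sigma$ of a group is $z/z(K)$ for a trial. For a draw it is the first unit of mass: $\bar\sigma_h=z_h$ for $h\ne\ell$, and $\bar\sigma_\ell=z_\ell-\delta$. The \emph{radius} and the \emph{score} of the group are
\[
R=\max_{h\in K}c_{ho},\qquad p=R+\sum_{h\in K}\bar\sigma_hc_{ho}.
\]

\subsection{Opening of facilities}\label{sec:loop}

Start from $z=z^0$. While a group exists, perform the step of a group of minimum score. Afterwards, open every facility independently with probability equal to its remaining mass.

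Since $\mu_{10}=1$, no age exceeds $10$. Each step opens a facility or increases an age, so there are at most $11|\F|$ steps. Masses are changed only by additions, subtractions and multiplications by $\lambda$, so their bit lengths stay polynomial.

A step \emph{hits} a set $B\subseteq\F$ if it opens a facility and its group intersects $B$. Let $M=7/6$, and note that $\lambda^{10}>0.859>1/M$.

\begin{lemma}\label{lem:basic}
The following hold throughout the loop.

\textup{(a)} If $B$ has been hit $n$ times, then $z(B)\ge z^0(B)/M-n$.

\textup{(b)} If $B(j,s)$ has age $k$ and mass at least $\mu_k$, then $j$ owns a group of score at most
$\int_0^s\bigl(2-\min\{1,z(B(j,\rho))\}\bigr)\dr$.
\end{lemma}

\begin{proof}
(a) Let $k_i$ be the age of $i$. The sum $\sum_{i\in B}\lambda^{10-k_i}z_i$ is at most $z(B)$ and starts at $\lambda^{10}z^0(B)$. It changes only at a hit, and then drops by at most one.

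(b) If the ball has mass at least one, take the draw of $j$. Otherwise its members of positive mass form a trial group. In both cases $R\le s$, and $1\ge\bar\sigma(B(j,\rho))\ge z(B(j,\rho))$ for $\rho<R$. The score equals $\int_0^R(2-\bar\sigma(B(j,\rho)))\dr$. \qed
\end{proof}

\section{Analysis}

Let $S$ be the set of opened facilities. Fix a client $j$, and write $d_i=c_{ij}$ and $B(\rho)=B(j,\rho)$. We first remove the part of the demand that the scaling pays for. If two or more connections remain, worst-case distance bounds are enough. If only one remains, we need average distances and the gain from trials.

\subsection{The residual demand}

Let $H=\{i:\gamma x_{ij}\ge1\}$. These facilities are open, and a connection to $i\in H$ costs at most $\gamma x_{ij}d_i$. So we may assume that $r=r_j-|H|\ge1$. Outside $H$, client $j$ has at least $r$ units of assignment. Let $\bar x$ be the first $r$ of them in the order of $j$, and put
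\[
v(\rho)=\gamma\sum_{i\in B(\rho)}\bar x_i,\qquad N(\rho)=|(S\setminus H)\cap B(\rho)|.
\]
Connecting $j$ to the $r$ nearest members of $S\setminus H$ costs $Z=\int_0^\infty(r-N(\rho))_+\dr$. Our goal is
\begin{equation}\label{eq:goal}
\E[Z]\le\gamma\sum_i\bar x_id_i=\int_0^\infty(\gamma r-v(\rho))\dr .
\end{equation}

A large facility with $\bar x_i>0$ has $x_{ij}<y_i$, so it is the last facility that $j$ uses. If there is one, we call it \emph{special}. It is open and contributes less than one to $v$.

Let $t_i=\bar x_i/y_i$ if $z_i^0>0$, and $t_i=0$ otherwise. Then $t_iz^0_i=\gamma\bar x_i$ unless $i$ is special. If $v(\rho)<\gamma r$, then $B(\rho)$ misses the last facility in the support of $\bar x$. In that case $B(\rho)$ has no special facility, its members of positive mass have $t_i=1$, and $z^0(B(\rho))=v(\rho)$.

Theorem~\ref{thm:poisson}(b), with the weights $t$ restricted to $B(\rho)$, gives
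\begin{equation}\label{eq:poisson}
\E[(r-N(\rho))_+]\le\Pi_r(v(\rho)).
\end{equation}
This includes the case of a special facility in $B(\rho)$. Indeed, by Jensen's inequality, replacing its sure contribution $1$ to $N(\rho)$ by an independent Poisson variable of mean less than $1$ can only increase the left side.

\subsection{Facilities that are certain to open}

For $1\le k\le r$ let $D_k=\min\{\rho:v(\rho)\ge kM\}$ and $Q_k=\int_0^\infty\varphi_k(v(\rho))\dr$, where
\[
\varphi_k(u)=\begin{cases}5-2(u/M-k+1)_+&\text{if }u<kM,\\0&\text{otherwise.}\end{cases}
\]
Note that $D_k\le Q_k$ and $Q_1\le Q_2\le\dots\le Q_r<\infty$.

\begin{lemma}\label{lem:sure}
With probability one, $N(Q_k)\ge k$.
\end{lemma}

\begin{proof}
Suppose that $B(D_k)$ has no special facility, so that $z^0(B(D_k))\ge kM$. As long as this ball has been hit fewer than $k$ times, its mass is at least one by Lemma~\ref{lem:basic}(a). The loop therefore continues, and by Lemma~\ref{lem:basic} the chosen group has score at most
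\[
\bar p=\int_0^{D_k}\bigl(2-(v(\rho)/M-k+1)_+\bigr)\dr .
\]
The diameter of a group is at most twice its score. Hence each of the first $k$ hits opens a facility within distance $D_k+2\bar p=Q_k$ of $j$. By (S2), these facilities are distinct.

If the ball contains the special facility, then $z^0(B(D_k))\ge(k-1)M$. The same argument applies to the first $k-1$ hits, and the special facility is the $k$-th facility. \qed
\end{proof}

\begin{lemma}\label{lem:two}
For $\rho\ge Q_1$ we have $\Pr[N(\rho)\le1]\le3e^{-v(\rho)}$.
\end{lemma}

\begin{proof}
Mark with the weights $t$ restricted to $B(\rho)$, and let $V=\sum_{i\in B(\rho)}t_iz_i$. If $B(\rho)$ contains the special facility, Theorem~\ref{thm:poisson}(b) gives the bound $e^{1-v(\rho)}$. Otherwise $V=v(\rho)$ initially, and the first hit of $B(D_1)$ opens a facility in $B(\rho)$. So $N(\rho)\le1$ requires that no marked facility opens at any other time.

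Let $Y=3e^{-V}$ before this hit and $Y=e^{-V}$ right after it, except that $Y=0$ once an earlier step has opened a marked facility. By Theorem~\ref{thm:poisson}(b), it suffices to show that no step up to and including the hit increases $Y$ in expectation.

For a group disjoint from $B(D_1)$ this is Theorem~\ref{thm:poisson}(a). A draw that intersects $B(D_1)$ is the hit, and leaves $Y\le e^{1-V}$ by (S2). A trial that intersects $B(D_1)$ leaves an expectation of at most
\[
e^{-V}\bigl(qe^m+3(1-q)e^{\eps m}\bigr)=e^{-V}\bigl(3+q(e^m-3\Gamma(m)/m)\bigr).
\]
This is at most $3e^{-V}$ by \eqref{eq:Gammam}, since $e^m\le2.97m$ on $[0.745,1]$. \qed
\end{proof}

\subsection{Average distances}

The next lemma extends the main distance estimate of~\cite{BA}. It bounds the expected distance from $j$ to a random member of a group, given that this member is not marked.

\begin{lemma}\label{lem:average}
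Let $K$ be a group with owner $o$ and radius $R$. Let $\sigma$ be any distribution on $K$, let $\tau\in[0,1]^K$, and let $\omega_h\ge0$ be nonincreasing along the order of $K$. Suppose that $c_{jo}\le s+R'$, where $0\le R'\le R$, and that
\[
T\ge s+R+\sum_h\sigma_h\min\{c_{ho},R'\}+\sum_h\sigma_h\tau_h(d_h-s)_+ .
\]
Then $\sum_h\sigma_h(1-\tau_h)\omega_h(d_h-T)\le0$.
\end{lemma}

\begin{proof}
Put $a_h=\min\{c_{ho},R'\}$, and call the two sums in the hypothesis $E_1$ and $E_2$. We may assume that $\alpha=\sum_h\sigma_h\tau_h<1$. Let $\bar a\le R'$ be the mean of $a_h$ under the weights $\sigma_h(1-\tau_h)$.

Every $h$ satisfies $c_{jo}\le s+(d_h-s)_++a_h$. This is the triangle inequality if $c_{ho}\le R'$, and follows from the hypothesis otherwise. Give these inequalities the weights $\sigma_h\tau_h$, and give $c_{jo}\le s+R'$ the weight $1-\alpha$. Their sum is
\[
c_{jo}\le s+E_1+E_2+(1-\alpha)(R'-\bar a).
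\]
Since $c_{ho}\le a_h+R-R'$, the mean of $c_{jo}+c_{ho}$ under the weights $\sigma_h(1-\tau_h)$ is at most
\[
c_{jo}+\bar a+R-R'\le s+R+E_1+E_2-\alpha(R'-\bar a)\le T .
\]
As $c_{ho}$ is nondecreasing along $K$, multiplying the weights by $\omega_h$ does not increase this mean. Finally, $d_h\le c_{jo}+c_{ho}$. \qed
\end{proof}

\subsection{A single remaining connection}

Define $\beta(u)=1+e^{\gamma}(\gamma-u-e^{-u})$ for $0\le u\le\gamma$. The following lemma says that the client does as well as under Poisson rounding with one more facility that is surely open at distance $P^*$.

\begin{lemma}\label{lem:one}
Let $r=1$ and $P^*=\int_0^\infty\beta(v(\rho))\dr$. Then $\E[Z]\le\int_0^{P^*}e^{-v(\rho)}\dr$.
\end{lemma}

With draws alone, Lemma~\ref{lem:average} would give the coefficient $3-u$ in place of $\beta(u)$ for $u<1$. This is good enough for $u\le\mu_0$, and the trials make up the difference for larger $u$. The proof is a potential argument, given in Appendix~\ref{app:one}.

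\subsection{Calculation}

The complete algorithm solves the LP, scales as in Section~\ref{sec:scaling}, opens facilities as in Section~\ref{sec:loop}, and gives each client its $r_j$ nearest open facilities.

\begin{theorem}\label{thm:main}
For every feasible $(x,y)$, the rounding takes polynomial time and always returns a feasible solution. Each facility $i$ opens with probability at most $\frac32y_i$, and each client $j$ has expected connection cost at most $\frac32\sum_ic_{ij}x_{ij}$. Hence FTFL has a randomized $3/2$-approximation algorithm, and the integrality gap of its LP-relaxation is at most $3/2$.
\end{theorem}

\begin{proof}
By (S1), facility $i$ opens with probability $\min\{1,\gamma y_i\}$. Feasibility follows from Lemma~\ref{lem:sure}. It remains to prove \eqref{eq:goal}. In the integrals we write $v$ for $v(\rho)$.

\smallskip\noindent\emph{Case $r=1$.} By Lemma~\ref{lem:one} and the definition of $\beta$,
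\[
\E[Z]\le\int_0^\infty(e^{-v}-e^{-\gamma})\dr+e^{-\gamma}P^*=\int_0^\infty(\gamma-v)\dr .
\]

\smallskip\noindent\emph{Case $r=2$.} Use \eqref{eq:poisson} for $\rho<Q_1$, and Lemmas~\ref{lem:sure} and~\ref{lem:two} for $\rho\ge Q_1$. Since $\Pi_2(u)=(u+2)e^{-u}$, we get
\[
\E[Z]\le\int_0^{Q_2}3e^{-v}\dr+\int_0^{Q_1}(v-1)e^{-v}\dr .
\]
Let $G(u)=(u-1)e^{-u}-2e^{-3}$ for $u<M$, and let $G(u)$ be the positive part of this expression for $u\ge M$. Because $D_1\le Q_1$, the bound is at most $\int_0^\infty\Psi(v)\dr$, where
\[
\Psi(u)=3(e^{-u}-e^{-3})+3e^{-3}\varphi_2(u)+G(u)+2e^{-3}\varphi_1(u).
\]
We check that $u+\Psi(u)\le3$ on $[0,3]$.
\begin{itemize}
\item On $[0,M)$ it equals $u+(u+2)e^{-u}+(20-4u/M)e^{-3}$. This function is convex, and its values at $0$ and $M$ are below $2.996$ and $2.95$.
\item On $[M,2M)$ we use $G\le e^{-2}-2e^{-3}<0.036$. The resulting bound $u+3e^{-u}+(18-6u/M)e^{-3}+0.036$ is convex, and its values at $M$ and $2M$ are below $2.74$ and $2.96$.
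\item On $[2M,3]$ we have $\Psi(u)=\Pi_2(u)-\Pi_2(3)\le3-u$.
\end{itemize}

\smallskip\noindent\emph{Case $r\ge3$.} By \eqref{eq:poisson} and Lemma~\ref{lem:sure},
\[
\E[Z]\le\int_0^{Q_r}\Pi_r(v)\dr\le\int_0^\infty\bigl(\Pi_r(v)+(\varphi_r(v)-1)\Pi_r(\gamma r)\bigr)\dr .
\]
So it suffices to show that $u+\Pi_r(u)+(\varphi_r(u)-1)\Pi_r(\gamma r)\le\gamma r$ on $[0,\gamma r]$. The function $u+\Pi_r(u)$ is nondecreasing and convex. This settles $u\ge rM$, and it reduces $u<rM$ to the two inequalities
\begin{equation}\label{eq:ends}
\Pi_r((r-1)M)+4\Pi_r(\gamma r)\le\frac r3+\frac76,\qquad
\Pi_r(rM)+2\Pi_r(\gamma r)\le\frac r3 .
\end{equation}
For $r=3,4$ they follow from the values below, which are rounded up.
\begin{center}
\begin{tabular}{c|ccc}
$r$ & \ $\Pi_r((r-1)M)$\ & \ $\Pi_r(rM)$\ & \ $\Pi_r(\gamma r)$\\\hline
3 & 1.008 & 0.487 & 0.246\\
4 & 1.024 & 0.534 & 0.234\\
5 &       & 0.568 & 0.217
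\end{tabular}
\end{center}
For $r=5$ the table gives $\Pi_r(rM)+4\Pi_r(\gamma r)\le r/3$, which implies both parts of \eqref{eq:ends}. This inequality persists for $r>5$, because $\Pi_r(ru)/r$ is nonincreasing in $r$. Indeed, $\Pi_r(ru)/r=\E[(1-\bar X_r)_+]$, where $\bar X_r$ is the mean of $r$ independent copies of $\Poi(u)$. The mean of $r+1$ copies is the average of the means of its $r$-element subsamples, so Jensen's inequality applies. \qed
\end{proof}

\noindent\textbf{Concluding remarks.}
The approximation threshold of FTFL lies between $1.463\ldots$ and $1.5$, and we have not been able to determine it. The optimal UFL algorithms rest on a rounding with marginals $y$ and connection factor $1+2/e$. No such rounding exists for FTFL, as the familiar gap instance for $k$-median shows. Take a star with $n$ leaves and unit edges. Put $y=1/(n-1)$ at the center and $y=1-1/(n-1)$ at each leaf. Place a client of requirement one at each leaf, and a client of requirement $n-1$ at the center. A rounding with marginals at most $y$ must then always open exactly $n-1$ facilities. So the leaf clients pay $2$ in total, against a fractional cost of $n/(n-1)$. An LP-rounding proof of the conjecture would therefore need a different intermediate statement.

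\appendix
\begin{center}\Large\textbf{Appendix}\end{center}

\section{Proof of Theorem~\ref{thm:poisson}}\label{app:poisson}

For random variables with values in $\{0,1,2,\dots\}$, write $X\preceq Y$ if $\E[X]=\E[Y]$ and $\E[(X-k)_+]\le\E[(Y-k)_+]$ for all integers $k\ge1$. This is the convex order: it says that $\E[\psi(X)]\le\E[\psi(Y)]$ for all convex $\psi$. It is preserved by taking mixtures and by adding an independent variable. A Bernoulli variable $\Ber(\theta)$ is below every variable of mean $\theta$. All sums of Bernoulli and Poisson variables below have independent terms.

Consider one step, and let $\xi$ indicate that it opens a marked facility. We claim that
\begin{equation}\label{eq:cx}
\xi+\Poi(t\cdot z')\preceq\Poi(t\cdot z),
\end{equation}
where the Poisson variable on the left is sampled after the step. Part (a) follows with $\psi(n)=(1-n)_+$. Part (b) follows by backward induction over the steps, starting from $\Ber(t_iz_i)\preceq\Poi(t_iz_i)$ for the final rounding.

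Facilities outside $K$ add the same independent term to both sides of \eqref{eq:cx}, so assume that $t$ vanishes there. Let $X$ be the left side and $a=t\cdot z$. By (S1), $\E[X]=a$.

In a trial, $X\le1$ on success and $X=\Poi(\lambda a)$ on failure. Hence $\E[(X-k)_+]\le\E[(\Poi(a)-k)_+]$ for $k\ge1$.

In a draw, put $\theta=t_\ell$ and $u=\sum_{h\ne\ell}t_h\hat z_h$. With probability $\pi$ we have $X=\Ber(\theta)+\Poi(u)$. Otherwise $X$ is a Bernoulli variable plus $\Poi(\theta\delta)$.

Suppose first that $u\le\theta\delta$, and let $\zeta=\theta\delta-u\le\theta$. Then $\Ber(\theta)\preceq\Ber(\theta-\zeta)+\Poi(\zeta)$. So $X$ is below the sum of a Bernoulli variable and $\Poi(\theta\delta)$, and this sum is below $\Poi(a)$.

Suppose now that $u>\theta\delta$, and let $W=\Poi(u-\theta\delta)$. Then $X=X'+\Poi(\theta\delta)$, where $X'=\Ber(\theta)+W$ with probability $\pi$, and $X'\le1$ otherwise. For $k\ge1$,
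\begin{align*}
\E[(X'-k)_+]&=\pi\theta\,\E[(W+1-k)_+]+\pi(1-\theta)\,\E[(W-k)_+]\\
&\le\E[(\Ber(\pi\theta)+W-k)_+]\le\E[(\Poi(\pi\theta+u-\theta\delta)-k)_+].
\end{align*}
Since $\pi\le z_\ell$, we have $\pi\theta+u\le a$. Thus $X'\preceq\Poi(a-\theta\delta)$, and \eqref{eq:cx} follows. \qed

\section{Proof of the bound for a single remaining connection}\label{app:one}

We prove Lemma~\ref{lem:one}. Let $D=D_1$. The function $\beta$ is concave and decreasing, with $\beta(0)>3$, $\beta(1)>1.5$, $\beta(M)>1$ and $\beta(\gamma)=0$. Therefore
\begin{equation}\label{eq:beta}
\beta(u)\ge1\quad(u\le M),\qquad\beta(u)\ge3(\gamma-u)\quad(u\ge1).
\end{equation}
In particular $P^*\ge D$. If a special facility lies in $B(P^*)$, the lemma follows from \eqref{eq:poisson}. Assume from now on that none does. Then $z^0(B(D))\ge M$.

\subsection*{The thresholds}

Put $\kappa=0.44$, $u_k=\mu_k/\lambda^k$, $\eta_0=1$ and
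\[
\eta_{k+1}=\eta_k\Bigl(1+\frac{\eps(1-\eps)\mu_k^2}{1-\mu_k}\Bigr)\qquad(0\le k\le9).
\]
The thresholds were chosen so that the last column below exceeds $3$. All entries are rounded down.
\begin{center}
\begin{tabular}{r|cccc}
$k$ & \ $\mu_k$\ & \ $\eta_k$\ & \ $\beta(u_k)$\ & \ $\kappa+\eta_k(\beta(u_k)-\kappa)+\mu_k$\\\hline
0 & \ 0.745\ & \ 1.000\ & \ 2.2560\ & 3.001\\
1 & 0.765 & 1.032 & 2.1805 & 3.001\\
2 & 0.785 & 1.070 & 2.1009 & 3.002\\
3 & 0.805 & 1.115 & 2.0171 & 3.003\\
4 & 0.825 & 1.170 & 1.9291 & 3.007\\
5 & 0.845 & 1.237 & 1.8366 & 3.012\\
6 & 0.870 & 1.321 & 1.7245 & 3.006\\
7 & 0.895 & 1.435 & 1.6066 & 3.009\\
8 & 0.925 & 1.597 & 1.4662 & 3.003\\
9 & 0.960 & 1.866 & 1.3012 & 3.006\\
10 & 1.000 & 2.501 & 1.1091 & 3.113
\end{tabular}
\end{center}
The function $\kappa+\eta_k(\beta(u)-\kappa)+\lambda^ku$ is concave in $u$ and exceeds $3$ at $0$ and at $u_k$. Hence
\begin{equation}\label{eq:table}
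\kappa+\eta_k(\beta(u)-\kappa)\ge3-\lambda^ku\qquad(0\le u\le u_k).
\end{equation}

\subsection*{The potential}

For the current state, let $w(\rho)=\sum_{i\in B(\rho)}t_iz_i$, and let $k(\rho)$ be the age of $B(\rho)$. For $\rho<D$ we have $w(\rho)=z(B(\rho))\le v(\rho)<M$. Define
\[
b(\rho)=\begin{cases}
\min\bigl\{3-w(\rho),\ \kappa+\eta_{k(\rho)}\bigl(\beta(v(\rho))-\kappa\bigr)\bigr\}&\text{if }\rho<D,\\
\beta(v(\rho))&\text{if }\rho\ge D,
\end{cases}
\]
\[
P=\int_0^\infty b(\rho)\dr,\qquad\Phi=\int_0^Pe^{-w(\rho)}\dr .
\]
By \eqref{eq:beta}, $b\ge1$ on $[0,D)$, so $P\ge D$. Initially $P\le P^*$ and $\Phi\le\int_0^{P^*}e^{-v(\rho)}\dr$.

In each step we mark with the weights $\tau_i=t_i\one(d_i\le P)$. The analysis \emph{stops} at the first step that opens a facility $h$ and either marks $h$ or lowers the mass of $B(D)$. At that moment we put $P=d_h$ in the definition of $\Phi$. By Theorem~\ref{thm:poisson}(b), the conditional expectation of $Z$ is then at most $\Phi$.

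Before the stop, masses in $B(D)$ change only through failed trials. So $z(B(D))\ge1$, and the stop occurs before the loop ends. It remains to show that no step up to and including the stop increases $\Phi$ in expectation.

Consider such a step, with group $K$, owner $o$, radius $R$ and score $p$. Let $\rho^*\le D$ be the least $\rho$ with $z(B(\rho))\ge\mu_{k(\rho)}$. For $\rho<\rho^*$ and $k=k(\rho)$ we have $\lambda^kv(\rho)\le w(\rho)<\mu_k$. So \eqref{eq:table} and Lemma~\ref{lem:basic}(b) give
\begin{equation}\label{eq:score}
b(\rho)=3-w(\rho)\quad(\rho<\rho^*),\qquad p\le\int_0^{\rho^*}(b(\rho)-1)\dr .
\end{equation}

Primes denote values after the step. Let $I(\rho)$ indicate that the step opens no marked facility in $B(\rho)$. Then
\begin{equation}\label{eq:tangent}
\Phi'\le\int_0^PI(\rho)e^{-w'(\rho)}\dr+I(P)\,e^{-w'(P)}(P'-P).
\end{equation}
This is an equality if a marked facility opens, and otherwise holds because $e^{-w'}$ is nonincreasing. By Theorem~\ref{thm:poisson}(a), the first term has expectation at most $\Phi$. If $K\cap B(D)=\emptyset$, the second term vanishes. So assume that $K$ intersects $B(D)$.

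\subsection*{The step is a draw}

We show that the second term of \eqref{eq:tangent} has nonpositive expectation. By \eqref{eq:beta} and \eqref{eq:score},
\begin{equation}\label{eq:room}
P\ge D+p+\int_D^\infty(\gamma-v(\rho))\dr\ge D+p+\sum_{h\in K}z_h\tau_h(d_h-D)_+ .
\end{equation}
All outcomes $h\ne\ell$ stop the analysis and lead to the same vector $z'$. Up to a positive factor, the expectation in question is therefore
\begin{equation}\label{eq:draw}
\sum_{h\ne\ell}\sigma_h(1-\tau_h)(d_h-P)+\sigma_\ell\,\vartheta\,(P_\ell-P).
\end{equation}
Here $P_\ell$ is the value of $P'$ when $\ell$ opens unmarked, and
\[
\vartheta=(1-\tau_\ell)\exp\Bigl(\tau_\ell\delta-\sum_{h\ne\ell}\tau_h\hat z_h\Bigr)\in[0,1].
\]
In both cases below we apply Lemma~\ref{lem:average} with $s=D$ and $T=P$. Its hypothesis on $T$ will follow from \eqref{eq:room}, because $\sigma\le z$ and $\bar\sigma\le z$.

\smallskip\noindent\emph{Case 1: every $i\in(K\setminus\{\ell\})\cap B(D)$ has $\hat z_i=z_i$.}
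If $\ell\in B(D)$, then $P_\ell=d_\ell\le P$. Otherwise opening $\ell$ leaves $B(D)$ unchanged, and $P_\ell=P$. So the last term of \eqref{eq:draw} is nonpositive. For the remaining sum, apply the lemma to $\bar\sigma$ and $\tau$, with $R'=R$, $\omega_\ell=0$ and $\omega_h=1-\pi\hat z_h/z_h$ for $h\ne\ell$. These $\omega_h$ are nonincreasing by the choice of $\hat z$, and $\bar\sigma_h\omega_h=\sigma_h$ for $h\ne\ell$.

\smallskip\noindent\emph{Case 2: some $i\in(K\setminus\{\ell\})\cap B(D)$ has $\hat z_i<z_i$.}
Then $P_\ell=d_\ell$. Put $R'=c_{io}$, so that $c_{jo}\le D+R'$. The distributions $\sigma$ and $\bar\sigma$ agree on all facilities before $i$. Hence
\[
\sum_h\sigma_h\min\{c_{ho},R'\}=\sum_h\bar\sigma_h\min\{c_{ho},R'\}\le p-R .
\]
Apply the lemma to $\sigma$, with $\tau_\ell$ replaced by $0$, with $\omega_\ell=\vartheta$, and with $\omega_h=1$ for $h\ne\ell$. Its conclusion is that \eqref{eq:draw} is nonpositive.

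\subsection*{The step is a trial}

Let $m=z(K)\ge0.745$ and $s=\min_{h\in K}d_h\le D$. Put
\[
a(\rho)=\sum_{h\in K\cap B(\rho)}\tau_hz_h,\qquad A=a(P),\qquad U=\sum_{h\in K}z_h(1-\tau_h)(d_h-P).
\]
We write $a$ for $a(\rho)$ inside integrals. With $\Gamma$ from \eqref{eq:Gamma}, let $L=(1-m)e^{\eps A}/\eps$ and
\[
g(a)=\Gamma(a)-(m-a)e^a=\sum_{n\ge2}g_na^n,\qquad g_n=\frac{n-m-(1-m)\eps^{n-1}}{n!}\ge0 .
\]
A success stops the analysis. From now on $b'$ and $P'$ denote the values after a failure. Take expectations in \eqref{eq:tangent}, and use $g\ge0$ and $w(\rho)\le w(P)$ for $\rho\le P$. This gives
\begin{equation}\label{eq:drift}
\frac mq\,e^{w(P)}\bigl(\E[\Phi']-\Phi\bigr)\le-\int_s^Pg(a)\dr+e^AU+L(P'-P).
\end{equation}

\paragraph{Bounding $U$.}
Apply Lemma~\ref{lem:average} to $\bar\sigma=z/m$ with $R'=R$ and $\omega=1$, first with all marking weights zero and then with the weights $\tau$. Since $\sum_h z_h\tau_h(d_h-s)=\int_s^P(A-a)\dr$, the two conclusions read
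\[
U\le mp-\int_s^P(m-a)\dr,\qquad
U\le(m-A)\Bigl(s+p-P+\frac1m\int_s^P(A-a)\dr\Bigr).
\]
Multiply them by $\theta_1=g(A)/A$ and by
\[
\theta_2=e^A-\theta_1=m\,\frac{e^A-1}{A}+(1-m)\,\frac{e^{\eps A}-1}{\eps A},
\]
respectively, taking limits if $A=0$. Both multipliers are nonnegative, and $\theta_1m+\theta_2(m-A)=\Gamma(A)$. Adding the two inequalities, we see that the right side of \eqref{eq:drift} is at most
\begin{equation}\label{eq:drift2}
\Gamma(A)(s+p-P)+\int_s^P\chi(\rho)\dr+L(P'-P),
\end{equation}
where $\chi=\theta_1a-g(a)+\theta_2(m-A)\Delta/m$ and $\Delta=A-a$. Note that $\chi=0$ for $\rho\ge P$.

\paragraph{Bounding $\chi$.}
Since $a\le A\le m\le1$,
\begin{align*}
\theta_1a-g(a)&=a\sum_{n\ge2}g_n(A^{n-1}-a^{n-1})\\
&\le a\Delta\sum_{n\ge2}\frac{(n-1)(n-m)m^{n-2}}{n!}=a\Delta\,\frac{e^m-1}{m}\le(e-1)a\Delta .
\end{align*}
Moreover $\theta_2\le(e-1)m+(1-m)e^{\eps A}$, and $(1-m)e^{\eps A}(m-A)\le\Gamma(A)-\Gamma(m)$. As $a+m-A=m-\Delta$, we obtain
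\[
\chi\le(e-1)\Delta(m-\Delta)+\bigl(\Gamma(A)-\Gamma(m)\bigr)\frac{\Delta}{m}.
\]
By \eqref{eq:Gammam}, the first term is at most $(e-1)m^2/4\le\kappa\Gamma(m)$. It is also at most $1.74\,\Gamma(m)\Delta/m$. Consequently
\begin{equation}\label{eq:chi}
\chi\le3\Delta\,\Gamma(A),\qquad
\Gamma(A)\,\hat b-\chi\ge\Gamma(m)(\hat b-\kappa)\quad\text{for all }\hat b\ge1 .
\end{equation}

\paragraph{One radius at a time.}
Put $\hat b(\rho)=b(\rho)-\one(\rho<s)-(b(\rho)-1)\one(\rho<\rho^*)$. By \eqref{eq:score}, the expression \eqref{eq:drift2} is at most
\[
\int_0^\infty\Bigl(L\,(b'-b)+\chi\,\one(\rho\ge s)-\Gamma(A)\,\hat b\Bigr)\dr .
\]
We check that the integrand is nonpositive everywhere.

If $\rho<s$, then $b'=b$ and $\hat b\ge0$.

If $\rho\ge D$, then $b'=b=\hat b\ge3(\gamma-v(\rho))\ge3\Delta$ by \eqref{eq:beta}, and the first part of \eqref{eq:chi} applies.

If $s\le\rho<D$, then $\hat b\ge1$. By the second part of \eqref{eq:chi}, it suffices to show that
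\begin{equation}\label{eq:last}
L\,(b'-b)\le\Gamma(m)(\hat b-\kappa).
\end{equation}
Suppose first that $b=3-w(\rho)$. Then $b'-b\le\eps m$, so the left side of \eqref{eq:last} is at most $(1-m)me^{\eps}<0.26m$. The right side is at least $0.99\cdot0.56\,m^2>0.41m$.

Suppose instead that $b<3-w(\rho)$. Then $\rho\ge\rho^*$ by \eqref{eq:score}, so
\[
\hat b=b=\kappa+\eta_k(\beta(v(\rho))-\kappa),\qquad k=k(\rho).
\]
If the age of $B(\rho)$ stays at $k$, then $b'\le b$. If it rises to $k+1$, then $K$ had a member of age $k$, and so $m\ge\mu_k$. Using $A\le m$ and $e^{-\eps m}\ge1-\eps m$, we get
\[
\frac{\Gamma(m)}{L}\ge\Bigl(1+\frac{\eps m}{1-m}\Bigr)e^{-\eps m}-1
\ge\frac{\eps(1-\eps)m^2}{1-m}\ge\frac{\eta_{k+1}}{\eta_k}-1\ge\frac{b'-b}{b-\kappa}.
\]
This proves \eqref{eq:last}. Hence $\E[\Phi']\le\Phi$ in every step, and Lemma~\ref{lem:one} follows. \qed

\end{document}
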